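\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bsQ}{\boldsymbol{Q}}
\newcommand{\bsy}{\boldsymbol{y}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rd}{\partial}

\begin{document}

\title{Elliptic Painlev\'e equation in topological string theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine an integrable structure of topological string theory
on the local half K3 surface, the non-toric Calabi-Yau threefold
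of the E-string. A discrete Fourier transform of its all genus
Gromov-Witten partition function is proved to be a tau function of
Sakai's elliptic Painlev\'e equation, with all eight parameters free.
Conversely, the bilinear form of that equation determines the
Gromov-Witten invariants from those of degree one. If the string
coupling is Diophantine, the series converges and, for generic
parameters, represents every solution whose initial value is close
to the anticanonical curve. The correspondence between Painlev\'e
tau functions and string partition functions thus holds at the top
of Sakai's classification.
\end{abstract}

\section{Introduction}

Takasaki \cite{Takasaki} showed that the open string amplitudes of a
generalized conifold form a tau function of a generalized
Ablowitz-Ladik hierarchy. His argument needs a toric diagram on a
strip, and his paper ends with the problem of going beyond this class.
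For toric threefolds with compact divisors, integrability is restored
by a sum over fluxes through the loops of the web diagram
\cite{ADKMV,WYZ}. This sum is a Fourier series of the kind that
Gamayun, Iorgov and Lisovyy found for the sixth Painlev\'e equation
\cite{GIL}. Formulas of the same kind have been proved for several
$q$-Painlev\'e equations \cite{JNS,BS}, and general conjectures were
put forward in \cite{BGT,BGM}.

All these Painlev\'e equations are degenerations of a single one, the
elliptic Painlev\'e equation of Sakai \cite{Sakai}. Its partner has
long been expected to be the E-string, that is, topological string
theory on the canonical bundle $K_S$ of a rational elliptic surface
$S$ \cite{MY,BGT}. The closest work in the physics literature concerns
blowup equations for E-strings \cite{GHKSW} and the bootstrap of
bilinear relations for discrete Painlev\'e systems \cite{KW}. To our
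knowledge, the expectation has not been proved. The threefold $K_S$ is
not toric, and the free fermion arguments of the toric case do not
apply to it.

We prove it in the following form. Put $V = E_8\otimes\CC$, with the
bilinear form $(\;|\;)$ of the positive definite lattice $E_8$. Write
$\ee(w) = e^{2\pi\sqrt{-1}w}$, $p = \ee(\omega)$, $q = \ee(\delta)$,
where $\omega$ is in the upper half plane $\HH$ and $2\pi\delta$ is
the string coupling, and let
\[
  \theta(w) = \sum_{r\in\ZZ+1/2}(-1)^{r-1/2}p^{r^2/2}\ee(rw),\qquad
  \theta(v\pm w) = \theta(v+w)\theta(v-w).
\]
The partition function of $K_S$ is a series
$Z(Q,x) = \sum_{k\ge0}Z_k(x)Q^k$ with $x\in V$. Its Fourier transform is
\begin{align}
  \tau(x)
  &= \sum_{r\in\ZZ+1/2}(-1)^{r-1/2}p^{r^2/2}\,
     \ee\Bigl(r\sigma + \frac{r(x|x)}{2\delta}\Bigr)Z(Qq^{-r},x)
     \nonumber\\
  &= \sum_{k=0}^\infty Q^kZ_k(x)\,
     \theta\Bigl(\sigma + \frac{(x|x)}{2\delta} - k\delta\Bigr).
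  \label{tau}
\end{align}
A triple $a_1,a_2,a_3\in V$ is called a frame if it is orthonormal and
$a_i\pm a_j\in E_8$ for all $i,j$, including $i=j$. We shall show that
\begin{equation}
  \sum_{i\in\ZZ/3\ZZ}\theta(x_{i+1}\pm x_{i+2})\,
  \tau(x+\delta a_i)\,\tau(x-\delta a_i) = 0,\qquad x_i = (a_i|x),
  \label{Hirota}
\end{equation}
for every frame. These are the equations of Ohta, Ramani and
Grammaticos \cite{ORG}, in Noumi's formulation \cite{Noumi}. They are
the bilinear form of the elliptic Painlev\'e equation \cite{KMNOY}.
Unlike the hypergeometric solutions \cite{KMNOY,Noumi}, the solution
(\ref{tau}) imposes no constraint on $x$, and it contains both
constants of integration, namely $\sigma$ and $Q$.

The proof of (\ref{Hirota}) is a Liouville type argument. The
Gopakumar-Vafa formula shows that the first non-zero $Q$-coefficient
of the left hand side has no poles in $\delta$. Modularity makes it a
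theta function of negative degree, so it vanishes. The required
modularity was predicted in \cite{HST,HKK}. Oberdieck and Pixton
\cite{OP} proved it for the formal expansion at $\delta=0$, but the
argument needs functions defined on the whole $\delta$-plane. To obtain
them, we estimate the growth of the amplitudes by cutting $K_S$ into
pieces that are made of strips.

Section 2 collects the known facts on $Z$ that we use. Section 3
contains the growth estimate, and Section 4 the continuation in
$\delta$. The bilinear equations are proved in Section 5. Section 6
deals with uniqueness, convergence and initial values. The results are
gathered into a theorem in Section 7. Appendix A derives the vertex
formula used in Section 3.

\section{Partition function of local half K3 surface}

Let $S\to\PP^1$ be a generic rational elliptic surface with a section
$B$ and fiber class $F=-K_S$. The orthogonal complement of $B$ and $F$
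is $E_8$ with the sign of the form reversed, so a class in
$H_2(S,\ZZ)$ can be written as
\[
  \beta = kB + nF + \lambda,\qquad \lambda\in E_8.
\]
Since $F$ and $B+F$ are nef and their sum is ample, effective classes
have $k,n\ge0$, and only finitely many of them have given $k$ and $n$.
For $k>0$, a connected curve in $K_S$ lies in $S$. Hence the
Gromov-Witten invariants $N_{g,\beta}$ of $K_S$ are defined, and they
are invariant under deformation of $S$. We set
\begin{gather*}
  \bsQ^\beta = Q^kp^{n-k/2}\ee((\lambda|x)),\qquad
  \calF_\beta = \sum_{g\ge0}N_{g,\beta}(2\pi\delta)^{2g-2},\\
  \sum_{k\ge1}\calF_kQ^k = \sum_{\beta\cdot F>0}\calF_\beta\bsQ^\beta,
  \qquad
  Z = \exp\Bigl(\sum_{k\ge1}\calF_kQ^k\Bigr) = \sum_{k\ge0}Z_kQ^k,
\end{gather*}
and $[j] = q^{j/2}-q^{-j/2}$.

Theorems on compact threefolds apply to $Z$ through the Schoen
threefold $X = S\times_{\PP^1}S'$, where $S'$ is a second generic
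rational elliptic surface with a section $B'$. The preimage of $B'$ in
$X$ is a copy of $S$ with normal bundle $K_S$. A connected curve whose
class projects to $kB'$, $k>0$, lies in this copy, because $B'$ is an
exceptional curve. Thus the $N_{g,\beta}$ are invariants of $X$.

\begin{lemma}\label{lem:GV}
$\calF_\beta$ is the expansion at $\delta=0$ of a rational function of
$q$. If $d$ is the largest integer dividing $\beta$, then
$[d]^2\calF_\beta$ is a polynomial in $q+q^{-1}$ of degree at most
$kn+d$.
\end{lemma}

\begin{proof}
By \cite{IP,DIW}, the Gopakumar-Vafa formula
\[
  \calF_\beta = \sum_{j|d}\frac1j\sum_{g\ge0}n_{g,\beta/j}(-[j]^2)^{g-1}
\]
holds on $X$, and the sum over $g$ is finite. It remains to show that
$\calF_\beta = O(q^{-kn})$ as $q\to0$.

By \cite{PP}, $\calF_\beta$ is the coefficient of the class $\beta$ in
the logarithm of the stable pair series of $X$. A pair with support
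curve $\Sigma$ contributes to that series a power $q^m$ with
$m\ge\chi(\mathcal{O}_\Sigma)$. The connected components of the curves
that occur are supported on $S$ or on fibers of $X\to S'$. Since $kn$
is superadditive on effective classes, it is enough to prove
$\chi(\mathcal{O}_\Sigma)\ge-kn$ for each of these two types.

If $\Sigma$ is supported on $S$, filter $\mathcal{O}_\Sigma$ by the
powers of the ideal of $S$. The graded pieces are
$\mathcal{O}_{\Sigma_j}\otimes K_S^{-j}$ for subschemes
$\Sigma_j\subset S$ whose classes $\beta_j$ add up to $\beta$. Their
Euler characteristics are at least
$-\beta_j\cdot(\beta_j+K_S)/2\ge-k_jn_j$. If $\Sigma$ is supported on
a fiber, then $\mathcal{O}_\Sigma$ is an iterated extension of
quotients of the structure sheaf of that fiber. The fiber is integral
of arithmetic genus one, so $\chi(\mathcal{O}_\Sigma)\ge0$.
\end{proof}

An element
$\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of
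$\mathrm{SL}_2(\ZZ)$ sends $\omega$ to $(a\omega+b)/(c\omega+d)$ and
divides $x$, $\delta$ and all other elliptic variables by $c\omega+d$.
Given a quadratic form $I$ in these variables, we say that a function
$f$ has \emph{index} $I$ if
\[
  f\circ\gamma = J_\gamma(\omega)\,
  \ee\Bigl(\frac{cI}{c\omega+d}\Bigr)f
  \quad\text{for all }\gamma,
\]
where the \emph{multiplier} $J_\gamma$ is holomorphic and nowhere
zero. For example, $\theta(w)$ has index $w^2/2$.

\begin{lemma}[Oberdieck and Pixton]\label{lem:OP}
The coefficients of $Z_k$, as a Laurent series in $\delta$, are
holomorphic on $V\times\HH$. They are $E_8$-periodic in $x$, and
\begin{equation}
  Z_k(x+\omega\lambda)
  = \ee\bigl(-k(\lambda|x)-k\omega(\lambda|\lambda)/2\bigr)Z_k(x),
  \qquad\lambda\in E_8.
  \label{elliptic}
\end{equation}
As such a series, $Z_k$ has index
\begin{equation}
  I_k = \frac k2(x|x) - \frac{k(k+1)}2\delta^2
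  \label{index}
\end{equation}
and multiplier $\varepsilon(\gamma)^k$, where
$\varepsilon(\gamma)=\pm1$ is the character of $\eta(\omega)^{12}$.
\end{lemma}

\begin{proof}
Let $\mathsf{Z}_\alpha$ be the coefficient of $\alpha\in H_2(S',\ZZ)$
in the partition function of $X$, and let $k$ be the degree of
$\alpha$ over $\PP^1$. By Theorem 1 and Corollary 1 of \cite{OP},
$\mathsf{Z}_\alpha$ has holomorphic coefficients and satisfies
(\ref{elliptic}). It has index
$k(x|x)/2+\alpha\cdot(\alpha+K_{S'})\delta^2/2$ and multiplier
$\varepsilon(\gamma)^{k+1}(c\omega+d)^{-6}$. Now use
$\mathsf{Z}_{kB'}=\mathsf{Z}_0Z_k$ and $\mathsf{Z}_0=\eta(\omega)^{-12}$.
\end{proof}

The law (\ref{elliptic}) also holds for $\calF_k$. It is equivalent to
the decomposition
\begin{equation}
  \calF_k = \sum_{\lambda\in E_8/kE_8}f_\lambda\,\Theta_\lambda(x),
  \label{decomposition}
\end{equation}
where
\[
  \Theta_\lambda(x) = \sum_{\lambda'\in\lambda+kE_8}
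     p^{(\lambda'|\lambda')/2k}\ee((\lambda'|x)),\quad
  f_\lambda = \sum_{n\ge0}\calF_{kB+nF+\lambda}\,
     p^{n-k/2-(\lambda|\lambda)/2k}.
\]

\section{Growth of amplitudes}

Our aim here is to show that the coefficients of $f_\lambda$ grow more
slowly than any exponential. We deform $S$ to a surface $S_0$ with a
$\CC^*$ action.

Take two disjoint sections $C,C'$ of a ruling of $\PP^1\times\PP^1$.
Blow up two points on each, in four different fibers, and then blow up
the nodes of these four fibers. The resulting surface $S_0$ is ruled,
with fiber class
\[
  R = D_i + 2B_i + D'_i,\qquad i=1,\ldots,4.
\]
Here $C,D_i,B_i,D'_i,C'$ is a chain of curves with self-intersections
$-2$, $-2$, $-1$, $-2$, $-2$. The anticanonical divisors $2C+\sum D_i$
and $2C'+\sum D'_i$ are disjoint, so $S_0$ is a rational elliptic
surface. We choose $B=B_1$. Let $P,P',t_i,t'_i,Q_i,Q_R$ be the
monomials $\bsQ^\beta$ of $C,C',D_i,D'_i,B_i,R$. The first four kinds
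have degree zero in $Q$, while $Q_i$ has degree one and $Q_R$ has
degree two.

For a partition $\mu$, put
\[
  \kappa(\mu)=\sum_{i\ge1}\mu_i(\mu_i-2i+1),\qquad
  \varphi_\mu(w)=\sum_{i\ge1}w^{\mu_i-i+1/2}.
\]
Let $q^{-\rho}=(q^{1/2},q^{3/2},\ldots)$ and
$\bsy_t=(q^{-\rho},tq^{-\rho})$. Infinite sums such as $\varphi_\mu(w)$
and the Schur functions $s_\mu(\bsy_t)$ are always understood as
rational functions. The basic strip amplitude is
\begin{equation}
  g_{\mu\alpha}(t)
  = \sum_\xi t^{|\xi|}s_{\mu/\xi}(\bsy_t)s_{\alpha/\xi}(\bsy_t).
  \label{strip}
\end{equation}
We show in Appendix A that $Z=\hat{Z}/\hat{Z}|_{Q=0}$, where
\begin{align}
  \hat{Z} &= \sum_{\mu,\nu}
   \frac{P^{|\mu|}P'^{|\nu|}}{s_\mu(q^{-\rho})^2s_\nu(q^{-\rho})^2}
   \exp\Bigl(-2\sum_{j\ge1}\frac{Q_R^j}{j}
        \varphi_\mu(q^j)\varphi_\nu(q^j)\Bigr)\nonumber\\
  &\qquad\times\prod_{i=1}^4\sum_\alpha
   g_{\mu\alpha}(t_i)(-Q_i)^{|\alpha|}q^{\kappa(\alpha)/2}
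   g_{\nu\alpha}(t'_i).
  \label{ruled}
\end{align}
In particular, $\hat{Z}|_{Q=0}=Y(P,t)Y(P',t')$ with
\[
  Y(P,t)=\sum_\mu P^{|\mu|}s_\mu(q^{-\rho})^{-2}
         \prod_{i=1}^4s_\mu(\bsy_{t_i}).
\]
This is the generating function of the $E$-polynomials of character
varieties of type $\tilde{D}_4$. By Theorem 1.2.3 of \cite{HLRV} and
the description of these varieties in Section 1.5.3 there,
\begin{equation}
\begin{gathered}
  \log Y=\sum_{j\ge1}\frac{y(P^j,t^j,q^j)}{j[j]^2},\\
  y(P,t,q)=\frac{P\prod_i(1+t_i)
     +p\bigl(q+4+q^{-1}+\sum_i(t_i+t_i^{-1})\bigr)}{1-p},
\end{gathered}
\label{Y}
\end{equation}
where $p=P^2t_1t_2t_3t_4$.

We shall estimate (\ref{ruled}) term by term for real $\delta$ at
$t_i=t'_i=-1$. At this point the summand of $Y$ is a $q$-analogue of
the pillowcase weight of Eskin and Okounkov \cite{EO}. Let $h$ run
over the hook lengths of $\mu$, and define
\[
  \calE_\pm(\mu)=\sum_h(\pm1)^h\log|1-q^h|.
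\]
By Littlewood's factorization, $s_\mu(\bsy_{-1})$ is either zero or
$\pm s_{\mu^0}(q^{-2\rho})s_{\mu^1}(q^{-2\rho})$, where $(\mu^0,\mu^1)$
is the $2$-quotient of $\mu$. The hook lengths of the $2$-quotient are
the halves of the even hook lengths of $\mu$
\cite[I.1, Ex.~8 and I.5, Ex.~24]{Macdonald}. The hook formula
therefore gives, for irrational real $\delta$,
\begin{equation}
  |s_\mu(q^{-\rho})|=e^{-\calE_+(\mu)},\qquad
  |s_\mu(\bsy_{-1})|\le e^{-(\calE_+(\mu)+\calE_-(\mu))/2}.
  \label{hook}
\end{equation}

\begin{lemma}\label{lem:hooks}
For almost every real $\delta$ there is a sequence $\epsilon_m=o(m)$
such that
\[
  -\calE_-(\mu)\le\epsilon_m,\qquad
  |\calE_+(\mu)-\calE_+(\mu')|\le\epsilon_m
\]
whenever $|\mu|\le m$ and $\mu/\mu'$ is a border strip.
\end{lemma}

\begin{proof}
For $|w|=1$, $w\ne1$, we have the standard identity
\[
  T_\mu(w):=\sum_h(w^h+w^{-h})=|1-w|^{-2}-|\varphi_\mu(w)|^2.
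\]
Since $|T_\mu|\le2m$, it gives
$|\varphi_\mu(w)|\le|1-w|^{-1}+\sqrt{2m}$. Removing a border strip
changes one element of the set $\{\mu_i-i+1/2\}$, so
$|\varphi_\mu-\varphi_{\mu'}|\le2$. Both $T_\mu(w)$ and
$|T_\mu(w)-T_{\mu'}(w)|$ are thus bounded above by
\[
  b_m(w)=\min(2m,|1-w|^{-2})+4\min(m,|1-w|^{-1}+\sqrt{2m}).
\]
The mean of $b_m$ over the unit circle is $O(\sqrt m)$.

Let $m\ge2$ and $r=1-m^{-2}$. Then
\[
  -2\sum_h(\pm1)^h\log|1-rq^h|=\sum_{j\ge1}\frac{r^j}{j}T_\mu(\pm q^j).
\]
The function $\psi(w)=\log|1-rw|-\log|1-w|$ has mean zero and is at
least $\frac12\log r$. Hence the mean of $|\psi|$ is $O(m^{-2})$. Both
inequalities of the lemma hold with
\[
  \epsilon_m=\sum_{j\ge1}\frac{r^j}{j}\bigl(b_m(q^j)+b_m(-q^j)\bigr)
   +2m\sum_{h=1}^m|\psi(q^h)|,
\]
and $\int_0^1\epsilon_m\,d\delta=O(\sqrt m\log m)$. Thus
$\sum_{l\ge1}2^{-l}\epsilon_{2^l}$ is integrable, and
$\epsilon_{2^l}=o(2^l)$ almost everywhere. For general $m$, use the
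bound belonging to the next power of two.
\end{proof}

\begin{lemma}\label{lem:radius}
For almost every real $\delta$, each series $f_\lambda$ in
(\ref{decomposition}) converges for $0<|p|<1$.
\end{lemma}

\begin{proof}
Fix $\delta$ for which Lemma \ref{lem:hooks} holds and
$|[j]|^{-1}=O(j^2)$. Call a Laurent series in a root of $p$
\emph{tame} if it converges in the punctured unit disk. Tame series
form a ring.

The $E_8$ components of the eight classes $D_i,D'_i$ are an orthogonal
basis of $V$. Hence there is a point $x^*=x^{(0)}+\omega x^{(1)}$, with
rational vectors $x^{(0)},x^{(1)}$, at which all $t_i$ and $t'_i$ equal
$-1$. At $x^*$, the monomial $\bsQ^\beta$ is a root of unity times
$(Qp^{-1/2})^kp^{\beta\cdot R/2}$, as one checks on $B,F,D_i,D'_i$.
Let $\hat{Z}_k$ be the coefficient of $Q^k$ in (\ref{ruled}). Each
$x$-derivative of $p^{k/2}\hat{Z}_k$, evaluated at $x^*$, is a power
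series in $p^{1/2}$. Its coefficient of $p^{m/2}$ comes from the terms
with $|\mu|+|\nu|=m$. We claim that this series is tame.

Only partitions $\alpha,\xi$ of size at most $k$ occur in $\hat{Z}_k$.
The exponential in (\ref{ruled}) and the derivatives of the monomials
give factors that grow polynomially in $m$. Let $\mathsf{p}_j^\perp$ be
the adjoint of multiplication by the $j$-th power sum. By the
Murnaghan-Nakayama rule, it sends $s_\mu$ to a signed sum of at most
$m$ functions $s_{\mu'}$, where $\mu/\mu'$ is a border strip of size
$j$. The skew function $s_{\mu/\xi}$ is obtained from $s_\mu$ by a
fixed polynomial in these operators. For any symmetric function $f$,
\[
  t\frac{\rd}{\rd t}f(\bsy_t)
  =-\sum_{j\ge1}\frac{t^j}{[j]}(\mathsf{p}_j^\perp f)(\bsy_t),
\]
and only $j\le m$ contribute in our situation. The contribution of
$(\mu,\nu)$ is therefore a sum of polynomially many terms, with
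polynomially bounded coefficients, of the form
\[
  \frac{\prod_{i=1}^4s_{\mu^{(i)}}(\bsy_{-1})}{s_\mu(q^{-\rho})^2}\cdot
  \frac{\prod_{i=1}^4s_{\nu^{(i)}}(\bsy_{-1})}{s_\nu(q^{-\rho})^2}.
\]
Here $\mu^{(i)}$ and $\nu^{(i)}$ arise from $\mu$ and $\nu$ by removing
a number of border strips that is bounded independently of $m$. By
(\ref{hook}) and Lemma \ref{lem:hooks}, the logarithm of the modulus
of the first fraction is at most
\[
  \frac12\sum_{i=1}^4
  \bigl(\calE_+(\mu)-\calE_+(\mu^{(i)})-\calE_-(\mu^{(i)})\bigr)
  \le\mathrm{const}\cdot\epsilon_m.
\]
The same holds for the second. There are $e^{O(\sqrt m)}$ pairs
$(\mu,\nu)$, so the claim follows.

By (\ref{Y}), $1/\hat{Z}_0$ is tame at $x^*$. Hence all $x$-derivatives
of $Z_k=\hat{Z}_k/\hat{Z}_0$ at $x^*$ are tame. So are those of
$\calF_k$, which is a polynomial in $Z_1,\ldots,Z_k$.

Differentiating (\ref{decomposition}) at $x^*$ now gives linear
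equations for the $f_\lambda$ in which all coefficients and right hand
sides are tame. For any given $\omega_0\in\HH$, the $k^8$ functions
$\Theta_\lambda$ are linearly independent. We can thus choose $k^8$ of
the equations whose determinant is non-zero at $\omega_0$. By Cramer's
rule, $f_\lambda$ is the expansion of a meromorphic function on the
unit disk that is regular at the point corresponding to $\omega_0$.
Since $\omega_0$ is arbitrary, $f_\lambda$ is tame.
\end{proof}

\begin{proposition}\label{prop:growth}
For fixed $k$ and $\lambda$, the coefficients of the Laurent polynomial
$[k]^2\calF_{kB+nF+\lambda}$ are bounded by $e^{o(n)}$ as $n\to\infty$.
\end{proposition}

\begin{proof}
On $|q|=1$, this is a real trigonometric polynomial $G_n$ of degree at
most $kn+k$, by Lemma \ref{lem:GV}. Let $0<\epsilon<1$. By Lemma
\ref{lem:radius}, there is a constant $M$ such that
$|G_n|\le Me^{\epsilon n}$ for all $n$, outside a set of measure
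$\epsilon$. The Remez inequality \cite[Section 5.1]{BE} states that a
trigonometric polynomial of degree $l$, bounded by $1$ outside a set of
measure $\epsilon$, is bounded everywhere by $e^{c_0l\epsilon}$ with an
absolute constant $c_0$. Thus
$\sup|G_n|\le Me^{\epsilon n+c_0\epsilon(kn+k)}$. Since $\epsilon$ is
arbitrary and the supremum bounds the coefficients, we are done.
\end{proof}

\section{Continuation in string coupling}

The estimate yields convergence in a narrow band around the real
$\delta$-axis. The modular images of this band fill the plane, and we
obtain the meromorphic functions anticipated in \cite{HKK}.

\begin{proposition}\label{prop:mero}
$Z_k$ is the expansion at $\delta=0$ of a meromorphic function of
$(x,\delta,\omega)\in V\times\CC\times\HH$ such that
$\Phi_k=Z_k\prod_{j=1}^k\theta(j\delta)^2$ is holomorphic. This
function has period $1$ in $\delta$ and obeys the transformation laws
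of Lemma \ref{lem:OP}.
\end{proposition}

\begin{proof}
Let $\calD$ be the domain $k|\im\delta|<\im\omega$. By Lemma
\ref{lem:GV}, Proposition \ref{prop:growth} and
(\ref{decomposition}), the Fourier series of $[l]^2\calF_l$, $l\le k$,
converges absolutely and locally uniformly on $\calD$. If
$l_1+\cdots+l_s=k$, then $[l_1]\cdots[l_s]$ divides $[1]\cdots[k]$.
Hence $\Phi_k$ is holomorphic on $\calD$, and its Taylor series at
$\delta=0$ can be computed term by term.

By Lemma \ref{lem:OP}, $\Phi_k\circ\gamma$ agrees near $\delta=0$ with
$\Phi_k$ times a function that is holomorphic and nowhere zero on
$V\times\CC\times\HH$. This continues $\Phi_k$ to $\gamma^{-1}\calD$.
Writing $\delta=\delta_1+\delta_2\omega$ with real $\delta_1,\delta_2$,
we have
\[
  \gamma^{-1}\calD=\{|d\delta_2-c\delta_1|<1/k\}.
\]
By Dirichlet's approximation theorem, every $(\delta_1,\delta_2)$
satisfies this inequality for some coprime integers $c,d$. Thus these
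domains cover $V\times\CC\times\HH$. For fixed $x$ and $\omega$ they
are convex and contain $\delta=0$, so the continuations agree on
overlaps. The periodicity holds on $\calD$ and the other laws hold near
$\delta=0$. All of them persist by analytic continuation.
\end{proof}

\begin{remark}
$\Phi_1$ has period $1$ and index zero in $\delta$, so it also has
period $\omega$. It is therefore independent of $\delta$. The genus
zero formula $\sum_nN_{0,B+nF}p^n=\prod_{n\ge1}(1-p^n)^{-12}$ of
\cite{BL} then gives the known expression
\begin{equation}
  Z_1(x)=-\frac{1}{\eta(\omega)^6\theta(\delta)^2}
   \sum_{\lambda\in E_8}p^{(\lambda|\lambda)/2}\ee((\lambda|x)).
  \label{Z1}
\end{equation}
\end{remark}

\section{Bilinear equations}

Let $E=\CC/(\ZZ+\omega\ZZ)$. By Proposition \ref{prop:mero}, the second
line of (\ref{tau}) is a well-defined formal power series in $Q$
whenever $\delta$ is not a torsion point of $E$.

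Fix a frame, and put $u=\sigma+((x|x)+\delta^2)/2\delta$. The left hand
side of (\ref{Hirota}) becomes $H=\sum_kH_kQ^k$, where
\begin{align}
  H_k&=\sum_{i\in\ZZ/3\ZZ}\theta(x_{i+1}\pm x_{i+2})
   \sum_{l+l'=k}Z_l(x+\delta a_i)Z_{l'}(x-\delta a_i)\nonumber\\
  &\qquad\qquad\times\theta(u+x_i-l\delta)\,\theta(u-x_i-l'\delta).
  \label{Hk}
\end{align}
We regard $x,u,\delta,\omega$ as independent variables.

\begin{lemma}\label{lem:index}
$H_k$ has index
\[
  \frac k2(x|x)+x_1^2+x_2^2+x_3^2+v^2-\frac{k^2}{4}\delta^2,
  \qquad v=u-\frac{k\delta}{2}.
\]
For fixed $x$ and $v$, it has period $2$ in $\delta$.
\end{lemma}

\begin{proof}
By (\ref{index}) and $(a_i|a_i)=1$, the index of
$Z_l(x+\delta a_i)\theta(u+x_i-l\delta)$ is
\[
  \frac l2(x|x)+l\delta x_i-\frac{l^2}{2}\delta^2
  +\frac12(u+x_i-l\delta)^2
  =\frac l2(x|x)+\frac12(u+x_i)^2-lu\delta.
\]
Add the corresponding expression for $l'$ and $-a_i$, and the index
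$x_{i+1}^2+x_{i+2}^2$ of the prefactor. The result is the stated form,
whatever $i$ and $l$ are. All terms also have the same multiplier,
namely $\varepsilon(\gamma)^k$ times that of $\theta^4$. The
periodicity follows from $2a_i\in E_8$ and the fact that the last two
theta functions in (\ref{Hk}) have the arguments
$v\pm(x_i+(l'-l)\delta/2)$.
\end{proof}

\begin{lemma}\label{lem:poles}
If $H_0=\cdots=H_{k-1}=0$, then $H_k$ is holomorphic.
\end{lemma}

\begin{proof}
We first work with formal Fourier series whose coefficients are
rational functions of $q^{1/2}$. By the first line of (\ref{tau}), the
coefficient of $\ee(mu)$ in $H$ is
\[
  H^{(m)}=(-1)^{m-1}\sum_i\theta(x_{i+1}\pm x_{i+2})
   \sum_{r+s=m}p^{(r^2+s^2)/2}\ee((r-s)x_i)\,U_{i,r},
\]
where $r,s\in\ZZ+1/2$ and
\begin{align*}
  U_{i,r}&=Z(Qq^{-r},x+\delta a_i)Z(Qq^{-s},x-\delta a_i)\\
  &=\exp\Bigl(\sum_\beta\calF_\beta\bsQ^\beta q^{-m(\beta\cdot F)/2}
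     \bigl(q^{\ell(\beta)}+q^{-\ell(\beta)}\bigr)\Bigr),\\
  \ell(\beta)&=(a_i|\lambda)-\frac{r-s}{2}\,\beta\cdot F.
\end{align*}
Choose one of these terms, say $U_0$, with linear form $\ell_0$. By the
definition of a frame, and because $m$ is fixed, the forms
$\ell\pm\ell_0$ take integer values on $H_2(S,\ZZ)$. Consequently
\[
  q^{\ell(\beta)}+q^{-\ell(\beta)}-q^{\ell_0(\beta)}-q^{-\ell_0(\beta)}
  =[(\ell+\ell_0)(\beta)]\,[(\ell-\ell_0)(\beta)]
\]
is divisible by $[d]^2$ if $d$ divides $\beta$. By Lemma \ref{lem:GV},
all coefficients of $U_{i,r}/U_0$, and hence those of $H^{(m)}/U_0$,
are Laurent polynomials in $q^{1/2}$. Since $U_0=1+O(Q)$ and
$H=O(Q^k)$, the series $H^{(m)}/U_0$ and $H^{(m)}$ have the same
coefficient of $Q^k$. Thus every Fourier coefficient of $H_k$ is a
Laurent polynomial in $q^{1/2}$.

On the domain $\calD$ of Section 4, the Fourier series of
$H_k\prod_{j\le k}[j]^2$ converges locally uniformly. Each of its terms
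is divisible by $\prod_{j\le k}[j]^2$ as a holomorphic function, so the
sum is too. Hence $H_k$ is holomorphic on $\calD$. By Lemma
\ref{lem:index} it is holomorphic on every $\gamma^{-1}\calD$, and
these domains cover the whole space.
\end{proof}

\begin{proposition}\label{prop:Hirota}
The series (\ref{tau}) satisfies (\ref{Hirota}) for every frame.
\end{proposition}

\begin{proof}
The equation $H_0=0$ is the classical three-term identity
\begin{equation}
  \sum_{i\in\ZZ/3\ZZ}\theta(x_{i+1}\pm x_{i+2})\theta(u\pm x_i)=0.
  \label{three-term}
\end{equation}
Let $k\ge1$ and assume $H_0=\cdots=H_{k-1}=0$. For fixed $x,v,\omega$,
the function $H_k$ is entire in $\delta$ by Lemma \ref{lem:poles}.
Lemma \ref{lem:index}, applied to the transformation
$\omega\mapsto-1/\omega$, gives
\[
  H_k(\delta+2)=H_k(\delta),\qquad
  H_k(\delta+2\omega)=\ee\bigl(k^2(\delta+\omega)\bigr)H_k(\delta).
\]
If $H_k$ were not identically zero, the argument principle would give
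it $-2k^2$ zeros in a period parallelogram. Hence $H_k=0$.
\end{proof}

\section{Initial values and convergence}

We now fix $\omega$ and a non-torsion $\delta$, and study $\tau$ as a
function of $(\sigma,Q)$. Let $N$ be the quotient of $\CC^2$ by
\[
  (\sigma,Q)\sim(\sigma+1,Q)\sim(\sigma+\omega,Q/q).
\]
This is a line bundle of degree zero on $E$, with
\begin{equation}
  H^0(E,N^j)=0\quad\text{for }j\ne0.
  \label{vanishing}
\end{equation}
Under these identifications, $\tau(x)$ is multiplied by factors that do
not depend on $Q$. It is thus a section of a line bundle on the formal
neighborhood $\hat{N}$ of the zero section.

Let us recall how a tau function gives a point in Sakai's space of
initial values (cf.\ \cite{KMNOY,Noumi,KNY}). Realize $E_8$ as the set
of vectors in $\ZZ^8\cup(\ZZ+1/2)^8$ with even coordinate sum. Let
$a_1,\ldots,a_8$ be the standard basis, and put
\[
  \phi=\frac14\sum_{i=1}^8a_i,\quad a'_i=a_i-\phi,\quad
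  x'=x+\delta\phi,\quad \zeta=(\phi|x)+\frac\delta4.
\]
Any three of the $a_i$, or of the $a'_i$, form a frame. Moreover
$x+\delta a_i=x'+\delta a'_i$, and the coordinates $x_i=(a_i|x)$ and
$x'_i=(a'_i|x')$ satisfy $x'_i=x_i-\zeta$. We call $x$ \emph{generic}
if none of
\[
  \theta(x_i\pm x_j),\quad\theta(x'_i\pm x'_j)\quad(i\ne j),\quad
  \theta(2\zeta),\quad\theta(2x_1),\quad Z_1(x+\delta a_1)
\]
vanishes. By (\ref{Z1}), generic points form a dense open set.

Let $\calV$ be the two-dimensional space spanned by the functions
$w\mapsto\theta(v\pm w)$, $v\in\CC$. For generic $x$, a comparison of
(\ref{Hirota}) with (\ref{three-term}) shows that there are unique
$\calV$-valued series $\vartheta,\vartheta'$ with
\[
  \vartheta(x_i)=\tau(x+\delta a_i)\tau(x-\delta a_i),\qquad
  \vartheta'(x'_i)=\tau(x+\delta a_i)\tau(x'-\delta a'_i)
\]
for $i=1,\ldots,8$. Their projective classes $[\vartheta],[\vartheta']$
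are the two dependent variables of the elliptic Painlev\'e equation. At
$Q=0$,
\[
  \vartheta(w)=\theta(u\pm w),\qquad\vartheta'(w)=\theta(u+\zeta\pm w).
\]
Since $\theta(2\zeta)\ne0$, these formulas embed $E$ in
$\PP(\calV)\times\PP(\calV)$ as a curve of bidegree $(2,2)$. It passes
through the eight distinct points
$\{\vartheta(x_i)=\vartheta'(x'_i)=0\}$. Blowing them up gives Sakai's
surface $\calS_x$, with exceptional curves $L_1,\ldots,L_8$. The strict
transform $E_x$ of the curve is anticanonical and has self-intersection
zero. Its complement is the space of initial values.

\begin{lemma}\label{lem:formal}
For generic $x$, the pair $([\vartheta],[\vartheta'])$ defines an
isomorphism $\Psi_x$ from $\hat{N}$ to the formal neighborhood of $E_x$
in $\calS_x$. The pull-back of $L_i$ is the divisor of
$\tau(x+\delta a_i)$.
\end{lemma}

\begin{proof}
At $Q=0$, the factors $\tau(x-\delta a_i)$ and $\tau(x'-\delta a'_i)$
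become $\theta(u-x_i)$ and $\theta(u+2\zeta-x_i)$, which have no common
zero. The ideal generated by $\vartheta(x_i)$ and $\vartheta'(x'_i)$ is
therefore generated by $\tau(x+\delta a_i)$. This gives the lift to
$\calS_x$ and the statement about $L_i$.

The normal derivative of $\Psi_x$ along $E$ is a homomorphism between
line bundles of degree zero. We only have to show that it is not zero.
If it were, $\rd_Q\Psi_x|_{Q=0}$ would be a section of
$T_E\otimes N^{-1}$, and would vanish by (\ref{vanishing}). Then
$\rd_Q\vartheta$ would be proportional to $\vartheta$ at $Q=0$. The
factor would be a section of $N^{-1}$, and would vanish too. But at
$Q=0$ and $u=-x_1$ we have
\[
  \rd_Q\vartheta(x_1)=Z_1(x+\delta a_1)\theta(\delta)\theta(2x_1)\ne0.
  \qedhere
\]
\end{proof}

Note that an automorphism of $\hat{N}$ that fixes $E$ pointwise is a
rescaling of $Q$. Indeed, its first order part is a rescaling because
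$H^0(E,T_E\otimes N^{-1})=0$. Its first deviation from this rescaling
would be a section of $(T_E\oplus N)\otimes N^{-j}$ with $j\ge2$, which
(\ref{vanishing}) excludes.

\begin{proposition}\label{prop:unique}
Let $\tilde{Z}_k$ be entire functions on $V$ with $\tilde{Z}_0=1$ and
$\tilde{Z}_1=Z_1$. If the series $\tilde\tau$ formed from them as in
(\ref{tau}) satisfies (\ref{Hirota}) for all frames and all $\sigma$,
then $\tilde{Z}_k=Z_k$ for all $k$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:formal} applies to $\tilde\tau$ as well. The resulting
isomorphism agrees with $\Psi_x$ to first order, and hence equals
$\Psi_x$. Thus $\tilde\tau(x+\delta a_1)/\tau(x+\delta a_1)$ is a
regular function on $\hat{N}$ that equals $1$ on $E$. By
(\ref{vanishing}) it is $1$. This holds for generic $x$, which
suffices.
\end{proof}

We call $\delta$ \emph{Diophantine} if the distance from $j\delta$ to
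$\ZZ+\omega\ZZ$ is at least $c_1j^{-c_2}$ for all $j\ge1$, with
constants $c_1,c_2>0$. Almost every complex $\delta$, and almost every
real $\delta$, has this property. Put
\begin{equation}
  \varrho=|Q|\exp\Bigl(\pi\,
   \frac{|\im x|^2-2\im w\,\im\delta}{\im\omega}\Bigr),
  \qquad w=\sigma+\frac{(x|x)}{2\delta}.
  \label{rho}
\end{equation}
This quantity is unchanged by $x\mapsto x+\delta a$ for any real vector
$a$.

\begin{proposition}\label{prop:conv}
Let $\delta$ be Diophantine. There is a constant $\varrho_0>0$,
depending only on $\omega$ and $\delta$, such that the power series
(\ref{tau}) converges absolutely and locally uniformly on
$\varrho<\varrho_0$. For generic $x$, $\Psi_x$ is a biholomorphic map
between neighborhoods of $E\subset N$ and $E_x\subset\calS_x$.
\end{proposition}

\begin{proof}
Let $x$ be generic. By Lemma \ref{lem:formal}, the normal bundle of
$E_x$ is $N$. Arnold's theorem \cite{Arnold} states that an elliptic
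curve in a complex surface, with a Diophantine normal bundle of degree
zero, has a neighborhood biholomorphic to a neighborhood of the zero
section of that bundle. Such a map, normalized along $E$, differs from
$\Psi_x$ by a rescaling of $Q$. Hence $\Psi_x$ converges.

The divisor of $\tau(x+\delta a_1)$ is therefore analytic. On the
members of a finite cover of $E$ by disks, we can write
\[
  \tau(x+\delta a_1)=s_\alpha\exp\Bigl(\sum_{j\ge1}h_{\alpha,j}Q^j\Bigr)
\]
with convergent $s_\alpha$. The coboundary of the $N^{-j}$-valued
cochain $(h_{\alpha,j})_\alpha$ consists of the $j$-th Taylor
coefficients of the convergent functions $\log(s_\alpha/s_{\alpha'})$,
so it grows at most exponentially in $j$. By Ueda's lemma
\cite[Lemma 4]{Ueda}, the norm of a $0$-cochain with values in a
unitary flat line bundle is at most a fixed constant times the norm of
its coboundary, divided by the distance of the bundle from the trivial
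one. Since $\delta$ is Diophantine, the $h_{\alpha,j}$ also grow at
most exponentially. Thus $\tau(x+\delta a_1)$ converges near $E$.

It remains to make this uniform in $x$. The functions
\begin{align*}
  \|\theta(w)\|&=|\theta(w)|\,e^{-\pi(\im w)^2/\im\omega},\\
  \|Z_k(x)\|&=|Z_k(x)|\,e^{\pi(k^2(\im\delta)^2-k|\im x|^2)/\im\omega}
\end{align*}
are well defined on $E$ and on the compact torus $V/(E_8+\omega E_8)$,
respectively, and
\begin{equation}
  |Q^kZ_k(x)\theta(w-k\delta)|
  =\varrho^k\,\|Z_k(x)\|\,\|\theta(w-k\delta)\|\,
   e^{\pi(\im w)^2/\im\omega}.
  \label{size}
\end{equation}
Letting $w$ run over a period parallelogram, we find that
$\sup_{k\ge1}\|Z_k(x)\|^{1/k}$ is finite on a dense open set. By
Baire's theorem, it is bounded on some non-empty open set.

The functions $k^{-1}\log\|Z_k\|$ with $Z_k\not\equiv0$ are
plurisubharmonic with respect to one fixed K\"ahler form on the torus.
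Such functions, normalized to have maximum zero, form a compact set in
$L^1$ \cite{GZ}. Their maximum thus exceeds their supremum on a given
open set by at most a constant. Hence $\|Z_k(x)\|\le\varrho_0^{-k}$ for
some $\varrho_0>0$ and all $x$ and $k$. Now (\ref{size}) completes the
proof.
\end{proof}

\section{Conclusion}

The elliptic Painlev\'e equation plays for the local half K3 surface
the role that the generalized Ablowitz-Ladik hierarchy plays for the
generalized conifolds. Propositions \ref{prop:Hirota},
\ref{prop:unique} and \ref{prop:conv} combine into the following
statement.

\begin{theorem}
Let $Z=\sum_kZ_kQ^k$ be the all genus Gromov-Witten partition function
of the local half K3 surface, and let $\tau$ be its Fourier transform
(\ref{tau}). Suppose that $\delta$ is not a torsion point of
$\CC/(\ZZ+\omega\ZZ)$.
\begin{itemize}
\item[(i)] As a formal power series in $Q$, $\tau$ satisfies all
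bilinear equations (\ref{Hirota}) of the elliptic Painlev\'e equation.
\item[(ii)] These equations, together with $Z_0=1$ and (\ref{Z1}),
determine the entire functions $Z_k$ uniquely. As $\delta$ and $\omega$
vary, they determine all invariants $N_{g,\beta}$ with
$\beta\cdot F>0$.
\item[(iii)] If $\delta$ is Diophantine, $\tau$ converges on a domain
$\varrho<\varrho_0$ that is invariant under the shifts of $x$ in
(\ref{Hirota}). For generic $x$, the map from $(\sigma,Q)$ to the
initial value of the solution identifies a neighborhood of the zero
section of $N$ with a neighborhood of the anticanonical curve of
$\calS_x$.
\end{itemize}
\end{theorem}

We add three comments on the scope of this result.

\paragraph{1.}
Near the anticanonical curve, $(\sigma,Q)$ is a complete set of
constants of motion, and the Gromov-Witten invariants give the Taylor
expansion of Arnold's linearizing map. The theorem says nothing about
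initial values far from that curve. Some arithmetic condition is needed
in (iii). Indeed, convergence of $\tau$ linearizes the neighborhood of
$E_x$, and Filip and Tosatti \cite{FT} have shown that linearization
fails for a dense $G_\delta$ set of nine-point configurations.

\paragraph{2.}
Section 5 uses only the Gopakumar-Vafa pole structure and the Jacobi
transformation laws. The quadratic part of the index (\ref{index}) in
$k$ is negative because the base curve $B'$ has negative
self-intersection. We expect the same mechanism to give bilinear
equations for other elliptic Calabi-Yau threefolds over negative
definite configurations of curves, but we have not proved this.

\paragraph{3.}
The refined E-string partition function should solve a quantized
elliptic Painlev\'e equation, in line with \cite{BGM}. This case is not
treated here. It would require refined versions of Lemmas \ref{lem:GV}
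and \ref{lem:OP} and of the growth estimate.

\appendix

\section{Vertex expression of partition function}

Formula (\ref{ruled}) is an instance of the ruled vertex proposed by
Diaconescu, Florea and Saulina \cite{DFS,DF}. We derive it from the
degeneration formula \cite{Li}, in the equivariant form used in
\cite{BP,Maulik}.

The torus $T=\CC^*$ acts along the ruling of $S_0$ and fixes $C$ and
$C'$ pointwise. Lift the action canonically to $K_{S_0}$. The fixed
locus consists of $C$, $C'$ and the eight nodes of the singular fibers,
since the canonical line has weight $\pm1$ at all these points. As this
locus is compact, equivariant residues define invariants in all
non-zero classes. For $k>0$ the moduli spaces are compact, and the
residues are the numbers $N_{g,\beta}$. Thus $Z$ is the disconnected
residue series divided by its value at $Q=0$.

The general fiber of $K_{S_0}$ over the base of the ruling is
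$A=T^*\PP^1$, and $T$ preserves the symplectic form of $A$. Write
$K_{S_0}=K_{S_0/\PP^1}\otimes\mathcal{L}$, where $\mathcal{L}$ is a
line bundle of degree $-2$ on the base. Degenerate the base to a
central line with six tails. Four tails carry one singular fiber each,
and $\mathcal{L}$ has degree $-1$ on them. The other two carry no
singular fiber, and $\mathcal{L}$ has degree $1$ on them. The central
piece of the threefold is $A\times\PP^1$. The blowups that define $S_0$
extend over this degeneration, and so do all divisor classes.

In each degree over the base, the contact conditions along $A$ span a
vector space. It has a basis indexed by pairs of partitions, one for
each fixed point of $A$. The relative invariants of $A\times\PP^1$ make
it a commutative Frobenius algebra. Each tail defines an element of
this algebra, and the residue series is the trace of the product of the
six elements. We use three known facts.

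\begin{itemize}
\item[(a)] Maps to $A\times\PP^1$, or to its rubber version, with
non-zero degree in $A$ contribute zero when the torus preserves the
symplectic form \cite{Maulik}. This applies to the central piece and to
the bubbles of the tails.

\item[(b)] By (a), the algebra is built from two copies of the level
$(0,0)$ theory of local curves with the anti-diagonal action. By
\cite[Section 7]{BP}, the irreducible characters of the symmetric
groups give an orthonormal basis $o_{\mu\nu}$ of the form
$o_{\mu\nu}=c_{\mu\nu}v_{\mu\nu}$, where the $v_{\mu\nu}$ are the
primitive idempotents. The trace of $v_{\mu\nu}$ is then
$c_{\mu\nu}^{-2}$.

\item[(c)] A tail with $\deg\mathcal{L}=-1$ is a toric threefold that
is Calabi-Yau relative to $A$. Let $C_0,\ldots,C_{l+1}$ be the chain
formed by its two sections $C_0,C_{l+1}$ and the components of the
invariant fiber opposite to $A$, and let $\varsigma_j=C_j^2$. By (a)
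and the mathematical theory of the topological vertex \cite{LLZ,LLLZ},
the element of this tail is $\sum G_{\mu\nu}o_{\mu\nu}$, where
\[
  G_{\mu_0\mu_{l+1}}=\sum_{\mu_1,\ldots,\mu_l}\,
   \prod_{j=0}^{l+1}(-1)^{\varsigma_j|\mu_j|}
      q^{\varsigma_j\kappa(\mu_j)/2}
   \prod_{j=1}^{l}\bsQ^{|\mu_j|C_j}
   \prod_{j=0}^{l}W_{\mu_j\mu_{j+1}}.
\]
This is computed with the two-dimensional Calabi-Yau torus. It may be
specialized to $T$, whose fixed locus is compact.
\end{itemize}

The two-leg vertex has the two expressions \cite{Zhou}
\begin{align*}
  W_{\mu\nu}&=s_\mu(q^\rho)s_\nu(q^{\mu+\rho})\\
  &=(-1)^{|\mu|+|\nu|}q^{(\kappa(\mu)+\kappa(\nu))/2}
    \sum_\xi s_{\mu/\xi}(q^{-\rho})s_{\nu/\xi}(q^{-\rho}),
\end{align*}
where $q^{\mu+\rho}=(q^{\mu_i-i+1/2})_{i\ge1}$. For the tail over
$\PP^1\times\PP^1$ with $\deg\mathcal{L}=-1$, the first expression and
the Cauchy identity give
\[
  G^{(0)}_{\mu\nu}=s_\mu(q^\rho)s_\nu(q^\rho)
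   \exp\Bigl(\sum_{j\ge1}\frac{Q_R^j}{j}
     \varphi_\mu(q^j)\varphi_\nu(q^j)\Bigr).
\]
The element of the tail with $\deg\mathcal{L}=1$ is the inverse of this
one, because the unit tail $A\times\PP^1$ degenerates to their product.
Let $G^{(1)},\ldots,G^{(4)}$ belong to the tails with singular fibers.
In the trace of the product, the constants $c_{\mu\nu}$ occur to the
power $4-2-2=0$. The residue series is therefore
\begin{equation}
  \sum_{\mu,\nu}P^{|\mu|}P'^{|\nu|}
   \bigl(G^{(0)}_{\mu\nu}\bigr)^{-2}\prod_{i=1}^4G^{(i)}_{\mu\nu}.
  \label{glued}
\end{equation}

In $G^{(i)}$, the sum over the partition on $D_i$ is a strip amplitude.
We use the vertex operators $\Gamma_\pm$ and the energy operator $L_0$
of \cite{Takasaki}, for which
$\langle\mu|\Gamma_-(\bsy)|\xi\rangle
=\langle\xi|\Gamma_+(\bsy)|\mu\rangle=s_{\mu/\xi}(\bsy)$. The second
expression of $W$ gives
\begin{align*}
  &\sum_\xi W_{\mu\xi}\,t^{|\xi|}q^{-\kappa(\xi)}W_{\xi\alpha}
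  =(-1)^{|\mu|+|\alpha|}q^{(\kappa(\mu)+\kappa(\alpha))/2}\\
  &\qquad\times\langle\mu|\Gamma_-(q^{-\rho})\Gamma_+(q^{-\rho})t^{L_0}
     \Gamma_-(q^{-\rho})\Gamma_+(q^{-\rho})|\alpha\rangle.
\end{align*}
After normal ordering, the operator becomes
$\Gamma_-(\bsy_t)t^{L_0}\Gamma_+(\bsy_t)$ times a scalar that depends
only on $t$ and $q$. The matrix elements of this ordered product are
(\ref{strip}). The same applies to $D'_i$.

The self-intersections of the first section in the four tails add up to
$C^2=-2$. The factor $q^{\kappa(\mu)}$ thus occurs in (\ref{glued}) to
the power $-1$ from the sections, $-1$ from
$s_\mu(q^\rho)^{-2}=q^{-\kappa(\mu)}s_\mu(q^{-\rho})^{-2}$, and $2$
from the four strips. These powers cancel, as do the signs
$(-1)^{|\mu|}$, and likewise for $\nu$. The partition $\alpha$ on $B_i$
keeps the weight $(-Q_i)^{|\alpha|}q^{\kappa(\alpha)/2}$. Hence
(\ref{glued}) equals (\ref{ruled}) up to a factor independent of $Q$,
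and $Z=\hat{Z}/\hat{Z}|_{Q=0}$.

\end{document}
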